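\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\Ia}{\mathcal{I}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\Ua}{\mathcal{U}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\proof}{\noindent{\bf Proof:} }
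\newcommand{\cqfd}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Dimension Free Contraction of\\ Stable Mean Field Particle Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth, nondegenerate mean field particle model contracts
exponentially fast, with constants independent of the number of particles, if
and only if its limiting nonlinear semigroup is exponentially stable. No
convexity, reversibility or smallness of the interaction is required. For
discrete generation models we deduce Laplace expansions valid for every time
horizon and population size, hence central limit theorems and moderate
deviation principles in all joint regimes. For McKean--Vlasov diffusions on the
torus we obtain dimension free contraction in quadratic Wasserstein distance
and in relative entropy. In the reversible case, the Gibbs measures satisfy a
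uniform logarithmic Sobolev inequality if and only if the free energy has a
single critical point and this point is nondegenerate. We also compute the
limit of the spectral gaps.
\end{abstract}

\section{Introduction}
\subsection{Mean Field Particle Models}

Let $E_n$, $n\geq0$, be Polish spaces, and let $K_{n,\eta}$ be Markov kernels
from $E_{n-1}$ into $E_n$ indexed by the probability measures
$\eta\in\Pa(E_{n-1})$. They define a nonlinear flow
\[
\eta_n=\Phi_n(\eta_{n-1}),\qquad \Phi_n(\eta):=\eta K_{n,\eta},\qquad
\Phi_{p,n}:=\Phi_n\circ\dots\circ\Phi_{p+1}.
\]
The associated particle model is the Markov chain
$\xi_n=(\xi^i_n)_{1\leq i\leq N}$ with initial law $\eta_0^{\otimes N}$ and
transitions
\begin{equation}\label{mf}
P_n(x,dy)=\prod_{i=1}^NK_{n,m(x)}(x^i,dy^i),\qquad
m(x):=\frac1N\sum_{i=1}^N\delta_{x^i}.
\end{equation}
We set $\eta^N_n=m(\xi_n)$ and $P_{p,n}=P_{p+1}\cdots P_n$. This framework
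contains the Feynman--Kac particle models of filtering and quantum Monte Carlo,
Gaussian mean field models, and collision models of gases \cite{fk}. Its
continuous time counterpart is a system of McKean--Vlasov diffusions.

On a fixed horizon the fluctuations of $\eta_n^N$ are well understood. Del
Moral and Rio \cite{rio} proved concentration inequalities. Moderate deviations
were obtained by Douc, Guillin and Najim \cite{dgn} for particle filters, and by
Del Moral, Hu and Wu \cite{dhw} for general models. In applications, however,
the system runs for a long time, and the main question is which long time
properties it inherits from the nonlinear flow. There are two kinds of answers.

The first kind assumes that the flow is stable, and compares $\eta_n^N$ with
$\eta_n$ uniformly in time. This approach goes back to Del Moral and Guionnet
\cite{dg}; see Delarue and Tse \cite{dt}, and \cite{bs,dmg} for recent
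developments. These estimates contain an error term that depends on $N$ and does
not decay in time. They therefore do not give the rate at which the particle
system itself forgets its initial state. For particle filters, forgetting in
$O(\log N)$ steps is proved in \cite{klsv}.

The second kind proves that the particle system contracts, or satisfies a
functional inequality, with constants independent of $N$. This is much stronger,
but the known proofs need additional structure: convex potentials
\cite{malrieu}, a weak interaction \cite{eberle,lwz,glwz}, a reversible model
whose energy or projected free energy is convex or nearly so
\cite{sw1,cnz,monm,bbd}, or finitely many types of particles \cite{bbl}. For
reversible diffusions, Delgadino, Gvalani, Pavliotis and Smith \cite{dgps}
conjectured that the logarithmic Sobolev constants of the particle systems
converge to that of the free energy. In particular they should stay positive
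when the latter is positive. S.~Wang \cite{sw2} obtained inequalities of this
type with an additive defect.

We show that no additional structure is needed: {\em stability of the flow is
necessary and sufficient for dimension free contraction}. To our knowledge this
is new in both discrete and continuous time. It extends the Laplace expansions
of \cite{dhw} to arbitrary horizons. It also proves the qualitative part of the
conjecture of \cite{dgps}, for smooth potentials on the torus with a unique
minimizer of the free energy. We do not identify the limit of the logarithmic
Sobolev constants. We also assume throughout that the noise is uniformly
nondegenerate, which \cite{dhw} does not.

The idea of the proof is as follows. Moving one particle changes the law of each
of the others by $O(1/N)$. A step by step coupling adds the absolute values of
these influences, which is why it needs a weak interaction. We express them
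instead through a likelihood ratio, which is within $N^{-1/2}$ of one. Its
linear term keeps the signs and reproduces the linearized flow. Its remainder is
of order $1/N$, while a Lipschitz observable fluctuates only by $\sqrt N$. So on
a fixed block of time, gradients are transported by the linearized flow up to a
{\em relative} error $N^{-1/2}$. One contracting block then suffices, in the
spirit of the finite size conditions of Dobrushin and Shlosman \cite{ds}.

\subsection{Outline of the paper}
Section~\ref{s2} states the results. Section~\ref{s3} proves the contraction
theorem for discrete generation models, and Section~\ref{s4} the Laplace
expansions. Section~\ref{s5} treats diffusions and Section~\ref{s6} Gibbs
measures. The Appendix collects classical estimates on McKean--Vlasov equations.

\subsection{Some notations}
The constants $0<c\leq C<\infty$ may change from line to line and depend only on
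the model. A subscript, as in $C_t$, indicates a further dependence.

For a signed measure $\sigma$ of zero mass we set
$\|\sigma\|=\sup\{\sigma(f):\osc(f)\leq1\}$. The Dobrushin coefficient of a
Markov kernel is $\beta(M)=\sup_{x,y}\|M(x,\cdot)-M(y,\cdot)\|$.

For $x\in E^N$, let $x^{j\to z}$ be $x$ with its $j$-th coordinate replaced by
$z$. For a bounded Borel function $F$ on $E^N$ we define the universally
measurable functions
\[
\osc_jF(x)=\sup_{z,z'}|F(x^{j\to z})-F(x^{j\to z'})|,\qquad
\Gamma_j(F)=(\osc_jF)^2+\frac1N\sum_{i=1}^N(\osc_iF)^2 .
\]
Note that $N^{-1}\sum_i\Gamma_i(F)\leq2\Gamma_j(F)$. The Lipschitz constant of
$F$ for the Hamming distance is $\Lip(F)=\sup_{j,x}\osc_jF(x)$. The
corresponding Wasserstein distance is
$\WW(\mu,\nu)=\sup\{\mu(F)-\nu(F):\Lip(F)\leq1\}$.

A function $U$ on $\Pa(E)$ belongs to $\Ca^k$ if it has $k$ successive
derivatives along segments of $\Pa(E)$, given on measures of zero mass by
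\[
D^lU(\eta)[\sigma_1,\dots,\sigma_l]
=\int\partial^lU(\eta;z_1,\dots,z_l)\,\sigma_1(dz_1)\cdots\sigma_l(dz_l).
\]
Here $\partial^lU$ is bounded, jointly measurable, and continuous in $\eta$ for
total variation. We let $|U|_l$ be the supremum of this expression over $\eta$
and $\|\sigma_i\|\leq1$, and set $[U]_k=|U|_1+\dots+|U|_k$. We normalize
$\partial U(\eta;z)=DU(\eta)[\delta_z-\delta_{z_0}]$ for a fixed point $z_0$.

\section{Description of the main results}\label{s2}
\subsection{Regularity conditions}

For discrete generation models we assume the following.
\begin{description}
\item[(H)] {\em There are $\epsilon\in(0,1)$, probability measures $\chi_n$ and
functions $g_n$ with $\sup_n\chi_n(g_n^2)<\infty$ such that
$K_{n,\eta}(x,dy)=k_{n,\eta}(x,y)\chi_n(dy)$. The map
$\eta\mapsto k_{n,\eta}(x,y)$ is in $\Ca^3$, measurably in $(x,y)$, and}
\[
\epsilon\leq k_{n,\eta}(x,y)\leq g_n(y),\qquad [k_{n,\cdot}(x,y)]_3\leq g_n(y).
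\]
\end{description}
We include the initialization by taking $E_{-1}$ to be a point and
$K_{0,\eta}=\chi_0=\eta_0$.

Condition (H) does not restrict the strength of the interaction. It holds for
collision models $k_\eta(x,y)=\int q(x,z,y)\eta(dz)$ with $c\leq q\leq C$. It
holds for the Gaussian kernels
$K_\eta(x,\cdot)=\mathcal N(\int a(x,z)\eta(dz),I)$ with $a$ bounded, on taking
$\chi(dy)\propto e^{-(|y|+\|a\|_\infty)^2/2}dy$. It also holds for the
Feynman--Kac models
\begin{equation}\label{FK}
\Phi_{n+1}(\eta)(f)=\frac{\eta(G_nM_{n+1}f)}{\eta(G_n)},\qquad
c\leq G_n\leq1,\qquad c\chi_n\leq M_n(x,\cdot)\leq C\chi_n ,
\end{equation}
with either $K_{n+1,\eta}=\Phi_{n+1}(\eta)$ or
$K_{n+1,\eta}=G_nM_{n+1}+(1-G_n)\Phi_{n+1}(\eta)$.

\begin{defi}
Let $K^\eta_{p,n}=K_{p+1,\eta}K_{p+2,\Phi_{p+1}(\eta)}\cdots
K_{n,\Phi_{p,n-1}(\eta)}$. Condition $(S_\lambda)$ holds if there is $C$ such
that, for all $p\leq n$ and all $\mu,\eta$,
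\begin{equation}\label{S}
\|\Phi_{p,n}(\mu)-\Phi_{p,n}(\eta)\|\leq Ce^{-\lambda(n-p)}\|\mu-\eta\|
\quad\mbox{and}\quad\beta(K^\eta_{p,n})\leq Ce^{-\lambda(n-p)} .
\end{equation}
The model is called stable if $(S_\lambda)$ holds for some $\lambda>0$.
\end{defi}
Since $\beta(K_{n,\eta})\leq1-\epsilon$, the second inequality is automatic for
small $\lambda$. It only serves to identify the best rate. The models (\ref{FK})
are stable; see \cite{dg} and \cite[Chapter 4]{fk}.

\subsection{Discrete generation models}

\begin{theo}\label{T1}
Under (H), the following are equivalent.
\begin{itemize}
\item[(i)] The model is stable.
\item[(ii)] There are $C,\lambda>0$ such that, for all $N$, $j$, $p\leq n$ and $F$,
\[
\Gamma_j(P_{p,n}F)\leq Ce^{-2\lambda(n-p)}\,P_{p,n}\Gamma_j(F).
\]
\item[(iii)] There are $C,\lambda>0$ such that, for all $N$, $p\leq n$ and
$\mu,\nu\in\Pa(E_p^N)$,
\[
\WW(\mu P_{p,n},\nu P_{p,n})\leq Ce^{-\lambda(n-p)}\,\WW(\mu,\nu).
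\]
\end{itemize}
The best rates also agree. Condition $(S_\lambda)$ implies (ii) and (iii) with
any rate $\lambda'<\lambda$, for all large $N$. Conversely, (iii) with rate
$\lambda$ for all large $N$ implies $(S_\lambda)$.
\end{theo}

\begin{cor}\label{C1}
For a stable model we have $\beta(P_{p,n})\leq CNe^{-c(n-p)}$, and the
Poincar\'e inequality
\[
\Var F(\xi_n)\leq C\sum_{j=1}^N\EE\big[(\osc_jF(\xi_n))^2\big].
\]
Moreover, any additive functional $B=\sum_{p=0}^nF_p(\xi_{p-1},\xi_p)$ satisfies
\begin{equation}\label{conc}
\log\EE\, e^{B-\EE B}\leq CN\sum_{p=0}^n\Lip(F_p)^2 .
\end{equation}
\end{cor}

We turn to moderate deviations. Take $U_p\in\Ca^3$ with $[U_p]_3\leq1$, and set
\[
S=\sum_{p=0}^nU_p(\eta^N_p),\qquad A=\sum_{p=0}^n[U_p]_3^2,\qquad
\Ua_p=\sum_{q=p}^nU_q\circ\Phi_{p,q},\qquad h_p=\partial\Ua_p(\eta_p;\cdot).
\]
The variance in the fixed horizon central limit theorem for $S$ is
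\[
\Sigma^2=\sum_{p=0}^n\eta_{p-1}\Big(K_{p,\eta_{p-1}}(h_p^2)
-\big(K_{p,\eta_{p-1}}h_p\big)^2\Big).
\]

\begin{theo}\label{T2}
For a stable model there is $C$ such that, for all $n$, $N$, $(U_p)$ as above
and $|\theta|\leq1$,
\[
\left|\frac1N\log\EE\, e^{N\theta(S-\EE S)}-\frac{\theta^2}{2}\Sigma^2\right|
\leq C\,\theta^2\left(|\theta|+\frac1{\sqrt N}\right)A .
\]
In addition, $|\EE S-\sum_pU_p(\eta_p)|\leq CN^{-1}\sum_p[U_p]_3$.
\end{theo}

\begin{cor}\label{C2}
Let $n$ and the $U_p$ depend on $N$ in any way, with $A\geq c$ and
$\Sigma^2\geq cA$. Then $\sqrt N(S-\EE S)/\Sigma$ converges in law to a standard
Gaussian variable as $N\to\infty$. It satisfies a moderate deviation principle
with rate function $x^2/2$ at every speed $1\ll\alpha(N)\ll NA$.
\end{cor}

With a single nonzero $U_p$, this is the moderate deviation principle of
\cite{dhw} for one observable, now uniform in time. For time averages it reaches
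all speeds up to $nN$. For example, consider the relative normalizing constant
$Z_n^N=\prod_{p<n}\eta_p^N(G_p)/\eta_p(G_p)$ of the model (\ref{FK}). Let
$\Sigma_n^2$ be the variance associated with $U_p(\eta)=\log\eta(G_p)$, $p<n$.
If $\Sigma_n^2\geq cn$, Corollary~\ref{C2} applies to $\log Z^N_n$ however fast
$n$ grows. Since $\EE Z_n^N=1$ \cite{fk}, Theorem~\ref{T2} with $\theta$ of
order $1/N$ also gives
\[
\EE\log Z^N_n=-\frac{\Sigma_n^2}{2N}+O(nN^{-3/2}).
\]
The central limit theorem for $n/N\to a\in(0,\infty)$ is due to B\'erard, Del
Moral and Doucet \cite{bdd}.

\subsection{Diffusion models}

Now let $E=\RR^d/\mathbb Z^d$ and $b\in C^\infty(E\times E,\RR^d)$. Write
$b(y,\mu)=\int b(y,z)\mu(dz)$, and consider
\begin{equation}\label{sde}
d\xi^i_t=b(\xi^i_t,\eta^N_t)\,dt+dB^i_t,\qquad1\leq i\leq N,
\end{equation}
with independent Brownian motions $B^i$. Let $P_t$ be the semigroup of this
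system and $\pi^N$ its invariant measure. Put
$L_\eta=\frac12\Delta+b(\cdot,\eta)\cdot\nabla$, and let $\Phi_t$ be the flow of
$\partial_t\eta_t=L_{\eta_t}^*\eta_t$. Let $K^\eta_{s,t}$ be the transitions of
the diffusion with generators $L_{\Phi_r(\eta)}$, $s\leq r\leq t$. Stability and
$(S_\lambda)$ are defined as in (\ref{S}), with $\Phi_t$ and $K^\eta_{0,t}$. We
write $H$ for relative entropy and $W_2$ for the quadratic Wasserstein distance
of the flat metric on $E^N$.

\begin{theo}\label{T3}
The following are equivalent.
\begin{itemize}
\item[(i)] The model is stable.
\item[(ii)] There is a stationary solution $\pi$ such that $\Phi_t(\mu)\to\pi$
weakly for every $\mu$, and $\|D\Phi_T(\pi)\|<1$ for some $T$.
\item[(iii)] There are $C,\lambda>0$ such that
$|\nabla P_tF|^2\leq Ce^{-2\lambda t}P_t|\nabla F|^2$ for all $N$, $t$ and
smooth $F$.
\item[(iv)] There are $C,\lambda>0$ such that
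$W_2(\mu P_t,\nu P_t)\leq Ce^{-\lambda t}W_2(\mu,\nu)$ for all $N,t,\mu,\nu$.
\end{itemize}
Under $(S_\lambda)$, any rate $\lambda'<\lambda$ is admissible for all large
$N$. These conditions imply that, for all $N$, $t$ and $\mu$,
\begin{equation}\label{ent}
W_2(\mu,\pi^N)^2\leq CH(\mu|\pi^N)\quad\mbox{and}\quad
H(\mu P_t|\pi^N)\leq Ce^{-ct}H(\mu|\pi^N).
\end{equation}
\end{theo}

Suppose finally that $b(y,z)=-\frac12\nabla_yV(y,z)$, with $V$ smooth and
symmetric. A confining potential can be included in $V$. Then
$\pi^N(dx)\propto\exp\{-\frac1{2N}\sum_{i,k}V(x^i,x^k)\}dx$. Writing
$V\mu=\int V(\cdot,z)\mu(dz)$, the free energy and its dissipation are
\[
\Fa(\mu)=\int\mu\log\mu+\frac12\,\mu^{\otimes2}(V),\qquad
\Ia(\mu)=\int|\nabla(\log\mu+V\mu)|^2d\mu .
\]
A critical point is a solution of $\pi\propto e^{-V\pi}$. We call it
nondegenerate if the Hessian $Q(\sigma)=\int\sigma^2/\pi+\sigma^{\otimes2}(V)$
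is positive for every nonzero $\sigma\in\LL_2(E)$ of zero mass.

\begin{theo}\label{T4}
The following are equivalent.
\begin{itemize}
\item[(i)] There is $C$ such that
$H(f\pi^N|\pi^N)\leq C\,\pi^N(|\nabla f|^2/f)$ for all $N$ and all smooth
positive densities $f$.
\item[(ii)] $\Fa$ has a unique minimizer, and $\Fa-\min\Fa\leq C\,\Ia$ on smooth
positive densities.
\item[(iii)] $\Fa$ has a unique critical point $\pi$, and it is nondegenerate.
\item[(iv)] The model is stable.
\end{itemize}
In this case the spectral gap of (\ref{sde}) converges to
$\min(\lambda_1,\lambda_2)$ as $N\to\infty$. Here $\lambda_1$ is the spectral gap
of the McKean--Vlasov equation linearized at $\pi$, and $\lambda_2$ is that of
$L_\pi$.
\end{theo}

The implication (i)$\Rightarrow$(ii) is essentially in \cite{dgps}. What is new
is the converse.

\section{A first order perturbation analysis}\label{s3}
\subsection{Some preliminary results}

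We start with a Lindeberg type expansion, used for functions of measures in
\cite{jt}.

\begin{lem}\label{lind}
Let $Y^1,\dots,Y^N$ be independent with laws $\nu_1,\dots,\nu_N$. Put
$\zeta_i=\delta_{Y^i}-\nu_i$ and
$\mu_i=N^{-1}(\sum_{k\leq i}\delta_{Y^k}+\sum_{k>i}\nu_k)$. For $U\in\Ca^2$,
\begin{equation}\label{lindeq}
N[U(\mu_N)-U(\mu_0)]=\sum_{i=1}^NDU(\mu_{i-1})[\zeta_i]
+\frac1N\sum_{i=1}^N\int_0^1(1-s)\,
D^2U\Big(\mu_{i-1}+\frac{s\zeta_i}N\Big)[\zeta_i,\zeta_i]\,ds .
\end{equation}
The terms of the first sum are martingale increments bounded by $|U|_1$. For
every $i$, we have $\|U(\mu_i)-U(\mu_0)\|_{\LL_2}\leq[U]_2/\sqrt N$.
\end{lem}
\proof Apply Taylor's formula to $\mu_i=\mu_{i-1}+\zeta_i/N$, and note that
$\mu_{i-1}$ depends only on $Y^1,\dots,Y^{i-1}$. The last claim follows by
stopping the sums at $i$.\cqfd

\begin{lem}\label{flow}
For $k\leq3$ we have $[U\circ\Phi_{p,n}]_k\leq C_{n-p}[U]_k$. If $\xi_p$ has
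independent coordinates with average law $\eta$, then
\begin{equation}\label{lln}
\|U(\eta^N_n)-U(\Phi_{p,n}(\eta))\|_{\LL_2}\leq C_{n-p}[U]_2/\sqrt N .
\end{equation}
For a stable model, the first constant can be replaced by $Ce^{-c(n-p)}$ and the
second by $C$.
\end{lem}
\proof By (H), the density of $\Phi_n(\eta)$ at $y$ is a $\Ca^3$ function of
$\eta$ with norm at most $Cg_n(y)$. The chain rule gives the first claim.

A measure of zero mass can be written as $\sigma=\|\sigma\|(\mu_+-\mu_-)$ with
probability measures $\mu_\pm$. Applying (\ref{S}) to $\eta+s(\mu_\pm-\eta)$ and
letting $s\to0$, we obtain under $(S_\lambda)$
\begin{equation}\label{DS}
\|D\Phi_{p,n}(\eta)[\sigma]\|\leq Ce^{-\lambda(n-p)}\|\sigma\| .
\end{equation}
Choose $\ell$ such that the maps $\Psi=\Phi_{p,p+\ell}$ satisfy
$\|D\Psi\|\leq1/2$. Then $|U\circ\Psi|_l\leq2^{-l}|U|_l+C\sum_{1\leq i<l}|U|_i$
for $l\leq3$. Iterating this triangular system gives the exponential decay.

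For (\ref{lln}), write the difference as the sum over $p\leq q\leq n$ of
\[
U\circ\Phi_{q,n}(\eta^N_q)-U\circ\Phi_{q,n}(\Phi_q(\eta^N_{q-1})),
\]
reading $\Phi_p(\eta^N_{p-1})$ as $\eta$. Then apply Lemma~\ref{lind} to each
term, conditionally on the past.\cqfd

\subsection{A commutation formula}

A tangent vector is a family $\bs=(\sigma^i)_{i\leq N}$ of measures of zero
mass. We set
\[
\bar\sigma=\frac1N\sum_i\sigma^i,\qquad
\langle\bs,F\rangle(x)=\sum_i\int\sigma^i(dz)\,F(x^{i\to z}).
\]
For $x\in E_{n-1}^N$ and $\eta=m(x)$, define the tangent vector $\bs J_n(x)$ by
\begin{equation}\label{J}
(\bs J_n(x))^i=\sigma^iK_{n,\eta}+DK_{n,\eta}[\bar\sigma](x^i,\cdot).
\end{equation}
Its average over $i$ is $D\Phi_n(\eta)[\bar\sigma]$. The next estimate is the
key to Theorem~\ref{T1}. Note that it requires no regularity of $F$.

\begin{prop}\label{comm}
For every bounded Borel function $F$,
\[
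\left|\langle\bs,P_nF\rangle(x)-\int P_n(x,dy)\,\langle\bs J_n(x),F\rangle(y)\right|
\leq\frac C{\sqrt N}\sum_j\|\sigma^j\|\,\big(P_n\Gamma_j(F)(x)\big)^{1/2}.
\]
In particular, $\Gamma_j(P_nF)\leq CP_n\Gamma_j(F)$.
\end{prop}
\proof We drop the index $n$. Let $\xi$ have law $P(x,\cdot)$, and put
$f_i(y)=\EE F(\xi^{i\to y})$. Fix $j$ and $z$, and set
\[
\gamma=(P\Gamma_j(F)(x))^{1/2},\qquad\tau=\delta_z-\delta_{x^j},\qquad
\eta'=m(x^{j\to z})=\eta+\tau/N .
\]
Both $\osc(f_j)$ and $N^{-1}\sum_i\osc(f_i)$ are at most $\gamma$. By the
Efron--Stein inequality \cite{blm}, $\Var F(\xi)\leq N\gamma^2$.

The variables $e_i=k_{\eta'}(x^i,\xi^i)/k_\eta(x^i,\xi^i)-1$ are independent and
centered, and $\EE e_i^2\leq\chi(g^2)/(\epsilon N^2)$. Let $L=\prod_i(1+e_i)$.
The terms in the expansion of this product are orthogonal, so
\[
\|L-1\|_{\LL_2}\leq\frac C{\sqrt N},\qquad
\Big\|L-1-\sum_ie_i\Big\|_{\LL_2}\leq\frac CN .
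\]
Let $Y$ be independent of $\xi$ with law $K_{\eta'}(z,\cdot)$. Then
$PF(x^{j\to z})=\EE[F(\xi^{j\to Y})L]$, and hence
\begin{align*}
PF(x^{j\to z})-PF(x)
&=\EE[F(\xi^{j\to Y})-F(\xi)]+\sum_i\EE[F(\xi)e_i]\\
&\quad+\EE\big[(F(\xi^{j\to Y})-F(\xi))(L-1)\big]
+\EE\Big[F(\xi)\Big(L-1-\sum_ie_i\Big)\Big].
\end{align*}
The last term is a covariance. By the Cauchy--Schwarz inequality, both terms on
the second line are at most $C\gamma/\sqrt N$ in absolute value. The first line
equals
\[
K_{\eta'}f_j(z)-K_\eta f_j(x^j)+\sum_i(K_{\eta'}-K_\eta)f_i(x^i).
\]
By (H) and Taylor's formula, this differs by at most $C\gamma/N$ from
\[
\tau K_\eta(f_j)+\frac1N\sum_iDK_\eta[\tau]f_i(x^i).
\]
We integrate with respect to $\sigma^j(dz)$, which turns $\tau$ into $\sigma^j$,
and sum over $j$. This proves the first claim. Taking for $\bs$ the single
component $\sigma^j=\delta_z-\delta_{z'}$ gives
$\osc_j(PF)\leq C(P\Gamma_j(F))^{1/2}$, and the second claim follows.\cqfd

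\begin{prop}\label{block}
Under $(S_\lambda)$, for all $p$ and $\ell\geq1$,
\[
\osc_j(P_{p,p+\ell}F)\leq\Big(C\ell e^{-\lambda\ell}+\frac{C_\ell}{\sqrt N}\Big)
\big(P_{p,p+\ell}\Gamma_j(F)\big)^{1/2}.
\]
\end{prop}
\proof Put $n=p+\ell$ and start the system from $\xi_p=x$. In this proof
$\eta_q=\Phi_{p,q}(m(x))$. Let $\bs_p$ have the single nonzero component
$\sigma_p^j=\delta_z-\delta_{z'}$, and set $\bs_{q+1}=\bs_qJ_{q+1}(\xi_q)$. Thus
$\bs_{q+1}$ is determined by $\xi_p,\dots,\xi_q$, and
$\|\sigma^i_q\|\leq C_\ell(1_{i=j}+1/N)$.

Apply Proposition~\ref{comm} to $P_{q+1,n}F$ at the point $\xi_q$, take
expectations, and sum over $q$. The errors are controlled by the second claim of
that proposition and Jensen's inequality. We obtain
\begin{equation}\label{iter}
\big|P_{p,n}F(x^{j\to z})-P_{p,n}F(x^{j\to z'})-\EE\langle\bs_n,F\rangle(\xi_n)\big|
\leq\frac{C_\ell}{\sqrt N}\big(P_{p,n}\Gamma_j(F)(x)\big)^{1/2}.
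\end{equation}
Put $\tau_q=N\bar\sigma_q$ and
$\beta_q=\beta(K_{q+1,\eta^N_q}\cdots K_{n,\eta^N_{n-1}})$, with $\beta_n=1$.
Solving the recursion (\ref{J}) gives
$\|\sigma^i_n\|\leq1_{i=j}\beta_p+CN^{-1}\sum_q\|\tau_q\|\beta_{q+1}$. Therefore
\[
|\langle\bs_n,F\rangle|\leq\Theta\,\Gamma_j(F)^{1/2},\qquad
\Theta:=\beta_p+C\sum_{q=p}^{n-1}\|\tau_q\|\,\beta_{q+1}.
\]
It remains to show that
$\|\Theta\|_{\LL_2}\leq C\ell e^{-\lambda\ell}+C_\ell/\sqrt N$.

We first compare $\tau_q$ with the deterministic measure
$\tau^\circ_q=D\Phi_{p,q}(\eta_p)[\delta_z-\delta_{z'}]$. We have
\[
\tau_{q+1}-\tau^\circ_{q+1}=D\Phi_{q+1}(\eta^N_q)[\tau_q-\tau_q^\circ]
+\big(D\Phi_{q+1}(\eta^N_q)-D\Phi_{q+1}(\eta_q)\big)[\tau^\circ_q].
\]
The density of $D\Phi_{q+1}(\mu)[\tau_q^\circ]$ at $y$ is a $\Ca^2$ function of
$\mu$ with norm at most $C_\ell g_{q+1}(y)$. We apply (\ref{lln}) for each $y$
and integrate in $y$. By induction, $\|\tau_q-\tau_q^\circ\|$ has $\LL_2$ norm
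at most $C_\ell/\sqrt N$. By (\ref{DS}),
$\|\tau^\circ_q\|\leq Ce^{-\lambda(q-p)}$.

In the same way, the variables
\begin{equation}\label{Xi}
\Xi_r=\int g_r(y)\,\big\|(K_{r+1,\eta^N_r}-K_{r+1,\eta_r})(y,\cdot)\big\|\,\chi_r(dy)
\end{equation}
have $\LL_2$ norm at most $C_\ell/\sqrt N$. In the product that defines
$\beta_q$, replace $\eta^N_r$ by $\eta_r$ one factor at a time, keeping the
first factor. After one transition all laws at time $r$ are dominated by
$g_r\chi_r$. Hence $\beta_q\leq Ce^{-\lambda(n-q)}+2\sum_{q<r<n}\Xi_r$. Since
$\beta_q\leq1$ and $\|\tau_q\|\leq C_\ell$, the bound on $\Theta$ follows.\cqfd

\subsection{Proof of Theorem \ref{T1}}

{\em (i)$\Rightarrow$(ii).} Assume $(S_\lambda)$ and let $0<\lambda'<\lambda$.
Choose $\ell$, and then $N_0$, so that the factor in Proposition~\ref{block} is
at most $e^{-\lambda'\ell}/\sqrt3$ for $N\geq N_0$. Then
\[
\Gamma_j(P_{p,p+\ell}F)\leq e^{-2\lambda'\ell}P_{p,p+\ell}\Gamma_j(F).
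\]
We iterate, and use Proposition~\ref{comm} for the fewer than $\ell$ remaining
steps. This gives (ii) with rate $\lambda'$ for $N\geq N_0$.

For $N<N_0$, the density of $P_n(x',\cdot)$ with respect to $P_n(x,\cdot)$ is
bounded in $\LL_2$, uniformly in $x,x'$. The Efron--Stein inequality then gives
$\osc(P_nF)^2\leq CP_n\Gamma_j(F)(x)$ for every $x$. Since
$\beta(P_q)\leq1-\epsilon^{N_0}$, (ii) holds for these $N$ with a positive rate.

{\em (ii)$\Rightarrow$(iii).} Taking suprema in (ii) gives
$\Lip(P_{p,n}F)\leq Ce^{-\lambda(n-p)}\Lip(F)$, which is (iii).

{\em (iii)$\Rightarrow(S_\lambda)$.} Let $\osc(f)\leq1$. Apply (iii) to
$\mu^{\otimes N}$ and $\eta^{\otimes N}$, which are at distance at most
$N\|\mu-\eta\|$, and test against $\sum_if(x^i)$. Dividing by $N$ and using
(\ref{lln}) gives the first inequality in (\ref{S}).

Next apply (iii) to $\delta_z\otimes\eta^{\otimes(N-1)}$ and
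$\delta_{z'}\otimes\eta^{\otimes(N-1)}$, and test against $f(x^1)$. The second
inequality in (\ref{S}) follows once we know that the law of $\xi^1_n$ tends to
$K^\eta_{p,n}(z,\cdot)$. With $\eta_q=\Phi_{p,q}(\eta)$, it suffices that
$\EE\|(K_{q+1,\eta^N_q}-K_{q+1,\eta_q})(\xi^1_q,\cdot)\|\to0$ for each $q$. For
$q=p$ this follows from Lemma~\ref{lind}. For $q>p$, the variable $\xi_q^1$ is
conditionally independent of the other particles, has density at most $g_q$, and
affects $\eta^N_q$ by at most $1/N$. So the expectation is at most
$\EE\,\Xi_q+C/N$, which tends to $0$ by (\ref{lln}).\cqfd

\subsection{Proof of Corollary \ref{C1}}

The first claim follows from $\|\mu-\nu\|\leq\WW(\mu,\nu)\leq N$. For the second,
write $\Var F(\xi_n)=\sum_p\EE\Var(P_{p,n}F(\xi_p)\,|\,\xi_{p-1})$. Then use the
Efron--Stein inequality and Theorem~\ref{T1}(ii).

For (\ref{conc}), let $\widetilde F_q(x)=\int P_{q+1}(x,dy)F_{q+1}(x,y)$, so that
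$\Lip(\widetilde F_q)\leq C\Lip(F_{q+1})$. Up to terms not involving $\xi_p$,
\[
\EE(B\,|\,\xi_0,\dots,\xi_p)=F_p(\xi_{p-1},\xi_p)
+\sum_{q=p}^{n-1}P_{p,q}\widetilde F_q(\xi_p).
\]
This is Lipschitz in $\xi_p$ with constant
$l_p=C\sum_{q\geq p}e^{-c(q-p)}\Lip(F_q)$. The bounded differences inequality
\cite{blm}, applied conditionally at each time, bounds the left side of
(\ref{conc}) by $N\sum_pl_p^2/8$. Young's convolution inequality ends the
proof.\cqfd

\section{Uniform Laplace expansions}\label{s4}
\subsection{A martingale decomposition}

By Lemma~\ref{flow} and Young's inequality, the numbers $a_p=[\Ua_p]_3$ satisfy
\[
a_p\leq C,\qquad\sum_pa_p^2\leq CA,\qquad\sum_pa_p\leq C\sum_p[U_p]_3 .
\]
In particular $\Sigma^2\leq CA$. Since $U_p=\Ua_p-\Ua_{p+1}\circ\Phi_{p+1}$,
\[
S-\sum_{p=0}^nU_p(\eta_p)
=\sum_{p=0}^n\big[\Ua_p(\eta^N_p)-\Ua_p(\Phi_p(\eta^N_{p-1}))\big].
\]
We expand the $p$-th term by (\ref{lindeq}), with $Y^i=\xi^i_p$ and
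$\nu_i=K_{p,\eta^N_{p-1}}(\xi^i_{p-1},\cdot)$. This gives
\[
N\Big(S-\sum_pU_p(\eta_p)\Big)=M+R,\qquad R=\sum_pR_p,\qquad|R_p|\leq a_p .
\]
Here $M$ is a martingale indexed by $(p,i)$ in lexicographic order, with
increments bounded by $a_p$. The bias estimate of Theorem~\ref{T2} follows. The
predictable bracket of $M$ is
\[
\langle M\rangle=\sum_pT_p,\qquad
T_p=\sum_{i=1}^N\Var_{\nu_i}\big(\partial\Ua_p(\mu_{i-1};\cdot)\big).
\]

\begin{lem}\label{br}
As functions of $(\xi_{p-1},\xi_p)$, we have $\Lip(R_p)\leq Ca_p/N$ and
$\Lip(T_p)\leq Ca_p^2$. Moreover $|\EE\langle M\rangle-N\Sigma^2|\leq C\sqrt NA$.
\end{lem}
\proof Changing $\xi^j_{p-1}$ or $\xi^j_p$ moves $\nu_i$ and $\zeta_i$ by at most
$C(1_{i=j}+1/N)$. It moves every $\mu_i$ by at most $C/N$. The Lipschitz bounds
follow from the formulae for $R_p$ and $T_p$.

Apply Lemmas~\ref{lind} and~\ref{flow} to the $\Ca^2$ function
$\partial\Ua_p(\cdot\,;z)$. For every $z$ and $i$ we get
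$\|\partial\Ua_p(\mu_{i-1};z)-h_p(z)\|_{\LL_2}\leq Ca_p/\sqrt N$. Since
$\nu_i\leq g_p\chi_p$, it follows that
\[
\EE\big|T_p/N-v_p(\eta^N_{p-1})\big|\leq Ca_p^2/\sqrt N,\qquad
v_p(\eta):=\eta\big(K_{p,\eta}(h_p^2)-(K_{p,\eta}h_p)^2\big).
\]
Finally $[v_p]_2\leq Ca_p^2$, so (\ref{lln}) lets us replace $\eta^N_{p-1}$ by
$\eta_{p-1}$ at the same cost.\cqfd

\subsection{Proof of Theorem \ref{T2} and Corollary \ref{C2}}

Fix $\theta$, and put $\delta=|\theta|+N^{-1/2}$, $r=1+\delta\leq3$ and
$T=N(S-\EE S)$. In this proof $\approx$ means equality up to a term bounded by
$CN\theta^2\delta A$.

For $|u|\leq3|\theta|$, let $\Lambda(u)$ be the sum of the conditional
logarithmic Laplace transforms at $u$ of the increments of $M$. Then
$X_u=uM-\Lambda(u)$ satisfies $\EE e^{X_u}=1$. A third order Taylor expansion
gives $\Lambda(u)\approx u^2\langle M\rangle/2$. By Lemma~\ref{br},
\begin{equation}\label{dec}
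uT\approx X_u+Y_u+\frac{u^2}2N\Sigma^2,\qquad
Y_u:=u(R-\EE R)+\frac{u^2}2\big(\langle M\rangle-\EE\langle M\rangle\big).
\end{equation}
By Lemma~\ref{br} and (\ref{conc}), for all real $s$,
\begin{equation}\label{Y}
\log\EE e^{sY_u}\leq Cs^2N\Big(\frac{u^2}{N^2}+u^4\Big)A
\leq Cs^2N\theta^2\delta^2A .
\end{equation}
H\"older's inequality with exponents $r$ and $r/\delta$ gives
\[
\EE e^{(X_{r\theta}+Y_{r\theta})/r}\leq\big(\EE e^{Y_{r\theta}/\delta}\big)^{\delta/r},
\qquad
\EE e^{\theta T/r-Y_{\theta/r}}\leq\big(\EE e^{\theta T}\big)^{1/r}
\big(\EE e^{-rY_{\theta/r}/\delta}\big)^{\delta/r}.
\]
Use (\ref{dec}) with $u=r\theta$ in the first inequality and with $u=\theta/r$
in the second. Together with (\ref{Y}), this yields
\[
\frac{\theta^2N\Sigma^2}{2r}-CN\theta^2\delta A\leq\log\EE e^{\theta T}
\leq\frac{r\theta^2N\Sigma^2}2+CN\theta^2\delta A .
\]
As $\Sigma^2\leq CA$, the theorem is proved.

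For the corollary, take $\theta=u/(\sqrt N\Sigma)$. The logarithmic Laplace
transform of $\sqrt N(S-\EE S)/\Sigma$ at $u$ is then $(1+o(1))u^2/2$ whenever
$u=o(\sqrt{NA})$. Fixed $u$ gives the central limit theorem. The choice
$u=s\sqrt{\alpha(N)}$ and the G\"artner--Ellis theorem give the moderate
deviations.\cqfd

\section{Contraction of diffusion models}\label{s5}
\subsection{Some preliminary results}

Let $\mathbf b$ be the drift of (\ref{sde}) on $E^N$. The operator norm of
$\nabla\mathbf b$ is at most $\|\nabla_1b\|_\infty+\|\nabla_2b\|_\infty$, so the
Bakry--\'Emery curvature is bounded below independently of $N$. We use the
following known results.
\begin{description}
\item[(B1)] Under such a curvature bound,
$|\nabla P_tF|\leq e^{Ct}P_t|\nabla F|$ and
$H(\mu P_1|\nu P_1)\leq CW_2(\mu,\nu)^2$. The measures $P_t(x,\cdot)$ satisfy
Poincar\'e and logarithmic Sobolev inequalities with a constant $C_t$. None of
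these constants depends on the dimension \cite[Chapter 2]{fyw}.
\item[(B2)] A logarithmic Sobolev inequality for $\nu$ implies
$W_2(\cdot,\nu)^2\leq CH(\cdot|\nu)$, with the same constant up to a universal
factor \cite{ov}.
\item[(B3)] The bound $|\nabla P_tF|^2\leq\kappa^2P_t|\nabla F|^2$ for all $F$ is
equivalent to the bound $W_2(\mu P_t,\nu P_t)\leq\kappa W_2(\mu,\nu)$ for all
$\mu,\nu$ \cite{kuwada}.
\end{description}

Fix $t\geq2$ and start the system from $x\in E^N$. Set
\[
\eta_s=\Phi_s(m(x)),\qquad K_{r,s}=K^{m(x)}_{r,s},\qquad
\rho^j_s=K_{0,s}(x^j,\cdot),
\]
so that $\eta_s=N^{-1}\sum_j\rho^j_s$. We write $X=O(\alpha)$ if
$\|X\|_{\LL_q}\leq C_{t,q}\,\alpha$ for every $q<\infty$. Let $\HH$ be the
Sobolev space $H^{-k}(E)$ for a fixed integer $k>d/2+1$. The next lemma is
classical, and its proof is recalled in the Appendix.

\begin{lem}\label{std}
(a) For $0<s-r\leq1$ and $q\in\{1,\infty\}$, we have
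$\|\nabla K^\eta_{r,s}f\|_{\LL_q(E)}\leq C(s-r)^{-1/2}\|f\|_{\LL_q(E)}$. For
$s-r\geq1/2$, the kernel $K^\eta_{r,s}$ has a density between $c$ and $C$.

(b) The derivative $\sigma_s=D\Phi_s(\eta)[\sigma]$ is the unique solution of
\[
\sigma_s(f)=\sigma K^\eta_{0,s}(f)
+\int_0^s\Phi_r(\eta)\big(b(\cdot,\sigma_r)\cdot\nabla K^\eta_{r,s}f\big)\,dr .
\]
For the total variation norm, the operators $D\Phi_s(\eta)$ and $K^\eta_{0,s}$
are bounded by $C_s$ and norm continuous in $\eta$. The map $\Phi_1$ is
Lipschitz from $\HH$ into $\LL_\infty(E)$.

(c) For $u\in\RR^N$ and $s\leq t$, we have
$\|\sum_iu_i(\delta_{\xi^i_s}-\rho^i_s)\|_\HH=O(|u|)$. In particular,
$\|\eta^N_s-\eta_s\|_\HH=O(N^{-1/2})$.
\end{lem}

\subsection{A cavity formula}

The particles are no longer conditionally independent over a time step. We
replace Proposition~\ref{com m} by an argument of cavity type \cite{tal}, in
which one particle at a time is disconnected from the others.

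Fix a smooth function $F$ with $\EE F(\xi_t)=0$, and put
\[
\gamma_j^2=\EE|\nabla_jF(\xi_t)|^2,\qquad
\gamma^2=\sum_j\gamma_j^2=P_t|\nabla F|^2(x).
\]
By (B1), $\|F(\xi_t)\|_{\LL_2}\leq C_t\gamma$. Let $\mathbf a=(a^j)_{j\leq N}$ be
bounded measurable vector fields on $[0,t]\times E$, with
$\|\mathbf a\|^2:=\sum_j\|a^j\|_\infty^2$. Define
\[
\Ra(\mathbf a)=\EE\Big[F(\xi_t)\sum_j\int_0^ta^j_s(\xi^j_s)\cdot dB^j_s\Big],
\qquad
\tau^j_s(f)=\int_0^s\rho^j_r\big(a^j_r\cdot\nabla K_{r,s}f\big)\,dr .
\]
These are the linear responses to the extra drifts $a^j$ of the particle system
and of a single particle in the field $\eta_s$. Let $\mathcal T\mathbf a$ be the
family whose $N$ components all equal $b(\cdot,\bar\tau_s)$, where
$\bar\tau=N^{-1}\sum_j\tau^j$. By Lemma~\ref{std}(a), $\mathcal T$ is a Volterra
operator with kernel at most $C_t(s-r)^{-1/2}$. Thus $I-\mathcal T$ has an
inverse of norm at most $C_t$.

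\begin{prop}\label{cav}
For $N\geq N_0(t)$ there are functions $f_j$ on $E$, not depending on
$\mathbf a$, such that $\|f_j\|_{\LL_1(E)}\leq C\gamma_j$ and
\[
\Big|\Ra(\mathbf a)-\Ra(\mathcal T\mathbf a)-\sum_j\tau^j_t(f_j)\Big|
\leq\frac{C_t}{\sqrt N}\,\gamma\,\|\mathbf a\| .
\]
\end{prop}
\proof Fix $j$ and let $\alpha=\|a^j\|_\infty$. We use three laws on path space.
\begin{itemize}
\item $\PP$ is the law of (\ref{sde}).
\item $\QQ$ is obtained from $\PP$ by deleting $b(\xi^i,\xi^j)/N$ from the drift
of every particle $i\neq j$.
\item $\QQ'$ is obtained from $\QQ$ by replacing the drift of particle $j$ by
$b(\xi^j_s,\eta_s)$.
\end{itemize}
Let $\widetilde B^i$ be the driving Brownian motions under $\QQ'$. Those under
$\QQ$ are then $B^j$ and $(\widetilde B^i)_{i\neq j}$. Under $\QQ$ and $\QQ'$ the
system $\xi^{-j}=(\xi^i)_{i\neq j}$ is autonomous. Under $\QQ'$ it is independent
of $\xi^j$, whose marginals are the $\rho^j_s$.

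{\em Changes of measure.} The drifts of the three laws differ by vectors of
Euclidean norm at most $C$. By Girsanov's theorem, their mutual densities have
all moments bounded uniformly in $N$. So the symbol $O$ has the same meaning
under each law. By Lemma~\ref{std}(c) the drift differences are in fact
$O(N^{-1/2})$. The Burkholder--Davis--Gundy inequality then shows that all
mutual densities are $1+O(N^{-1/2})$. Moreover $L=d\PP/d\QQ$ is the stochastic
exponential of
\[
X=\frac1N\sum_{i\neq j}\int_0^tb(\xi^i_s,\xi^j_s)\cdot d\widetilde B^i_s
=O(N^{-1/2}),
\]
so that $L-1-X=\int(L_s-1)\,dX_s=O(1/N)$. We also have
\[
Z:=\int_0^ta^j_s(\xi^j_s)\cdot dB^j_s=O(\alpha),\qquad
Z':=\int_0^ta^j_s(\xi^j_s)\cdot d\widetilde B^j_s=Z+O(\alpha N^{-1/2}).
\]
By It\^o's formula, $\EE_{\QQ'}[Z'f(\xi^j_s)]=\tau^j_s(f)$ for $s\leq t$.

{\em Splitting $F$.} Write $F(\xi_t)=F_0+F_1$, where
$F_0=\int_EF(\xi_t^{j\to y})\,dy$ depends only on $\xi^{-j}$. For $N\geq N_0(t)$,
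H\"older's inequality gives
\[
\|\nabla_jF(\xi_t)\|_{\LL_{3/2}(\QQ')}
\leq\gamma_j\big(\EE[(d\QQ'/d\PP)^4]\big)^{1/6}\leq2\gamma_j .
\]
Since $c\leq\rho^j_t\leq C$, the Poincar\'e--Wirtinger inequality on $E$ yields
$\|F_1\|_{\LL_{3/2}(\QQ')}\leq C\gamma_j$. Hence the function
$f_j(y)=\EE_{\QQ'}[F_1\,|\,\xi^j_t=y]$ satisfies
$\|f_j\|_{\LL_1(E)}\leq C\gamma_j$. Under each of the three laws,
\[
\|F_1\|_{\LL_{5/4}}\leq C_t\gamma_j,\qquad\|F_0\|_{\LL_{5/4}}\leq C_t\gamma .
\]
From now on, $\approx$ means equality up to
$C_t\alpha(\gamma_j/\sqrt N+\gamma/N)$. By H\"older's inequality, we may
therefore discard terms $O(\alpha N^{-1/2})$ that multiply $F_1$, and terms
$O(\alpha/N)$ that multiply $F_0$.

{\em The direct effect.} We have
$\EE[F_1Z]\approx\EE_{\QQ'}[F_1Z']=\tau^j_t(f_j)$.

{\em The effect through the other particles.} Under $\QQ$, the Brownian motion
$B^j$ is independent of $\xi^{-j}$, so $\EE_\QQ[Z\,|\,\xi^{-j}]=0$. Therefore
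\[
\EE[F_0Z]=\EE_\QQ[F_0Z(L-1)]\approx\EE_\QQ[F_0ZX]\approx\EE_{\QQ'}[F_0Z'X].
\]
We integrate out the independent path $\xi^j$ by the stochastic Fubini theorem:
\[
\EE_{\QQ'}[Z'X\,|\,\xi^{-j}]
=\frac1N\sum_{i\neq j}\int_0^tb(\xi^i_s,\tau^j_s)\cdot d\widetilde B^i_s .
\]
For $i\neq j$, the processes $\widetilde B^i$ and $B^i$ differ by a drift of size
at most $C/N$. So the last expression equals $X'+O(\alpha/N)$, where
\[
X'=\frac1N\sum_{i=1}^N\int_0^tb(\xi^i_s,\tau^j_s)\cdot dB^i_s=O(\alpha N^{-1/2}).
\]
Thus $\EE[F_0Z]\approx\EE_{\QQ'}[F_0X']\approx\EE[F_0X']\approx\EE[F(\xi_t)X']$.

Altogether, $\EE[F(\xi_t)Z]\approx\tau_t^j(f_j)+\EE[F(\xi_t)X']$. We sum over $j$
and bound the total error by the Cauchy--Schwarz inequality.\cqfd

\begin{prop}\label{block2}
Under $(S_\lambda)$, for $t\geq2$ and $N\geq N_0(t)$,
\[
|\nabla P_tF|\leq\Big(Cte^{-\lambda t}+\frac{C_t}{\sqrt N}\Big)
\big(P_t|\nabla F|^2\big)^{1/2}.
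\]
\end{prop}
\proof Let $v=(v^j)\in\RR^{dN}$ be a unit vector. We use an integration by parts
formula of Bismut type \cite{bismut}. The process
$\xi_s+\varepsilon(1-s)_+v$ starts at $x+\varepsilon v$ and coincides with $\xi$
after time $1$. Applying Girsanov's theorem to it and differentiating at
$\varepsilon=0$ gives
\[
\nabla P_tF(x)\cdot v=\EE\Big[F(\xi_t)\int_0^1w_s\cdot dB_s\Big],\qquad
w_s=v+(1-s)\nabla\mathbf b(\xi_s)v .
\]
Define deterministic vector fields by
\[
a^j_s(y)=1_{s\leq1}\Big(v^j+(1-s)\Big[\nabla_1b(y,\eta_s)v^j
+\frac1N\sum_i(\nabla_2b)(y,\rho^i_s)v^i\Big]\Big).
\]
Put $\kappa_j=|v^j|+N^{-1/2}$, so that $\|a^j\|_\infty\leq C\kappa_j$ and
$\sum_j\kappa_j^2\leq4$. By Lemma~\ref{std}(c),
$w^j_s-a^j_s(\xi^j_s)=O(\kappa_jN^{-1/2})$ for $s\leq1$. It\^o's isometry then
gives $|\nabla P_tF(x)\cdot v-\Ra(\mathbf a)|\leq C_t\gamma/\sqrt N$.

Apply Proposition~\ref{cav} to $\mathbf e=(I-\mathcal T)^{-1}\mathbf a$, and call
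$\sigma^j_s$ the single particle responses to $\mathbf e$. Since
$\Ra(\mathbf e)-\Ra(\mathcal T\mathbf e)=\Ra(\mathbf a)$, we get
\begin{equation}\label{rep}
\Big|\nabla P_tF(x)\cdot v-\sum_j\sigma^j_t(f_j)\Big|\leq\frac{C_t\gamma}{\sqrt N},
\qquad e^j_s=a^j_s+b(\cdot,\bar\sigma_s).
\end{equation}
We have $N^{-1}\sum_j\kappa_j\leq2/\sqrt N$. So Lemma~\ref{std}(a) and
Gronwall's lemma give $\|\bar\sigma_s\|\leq C/\sqrt N$ for $s\leq1$. For $s>1$
the fields $a^j$ vanish, and $N^{-1}\sum_j\rho^j_s=\eta_s$. Hence $\bar\sigma$
solves the linearized equation of Lemma~\ref{std}(b), that is,
$\bar\sigma_s=D\Phi_{s-1}(\eta_1)[\bar\sigma_1]$. As in (\ref{DS}), we conclude
that
\[
\|\bar\sigma_s\|\leq Ce^{-\lambda s}/\sqrt N\quad\mbox{and}\quad
\|e^j_s\|_\infty\leq Ce^{-\lambda s}\kappa_j\qquad(0\leq s\leq t).
\]
We next claim that
\[
\rho^j_s(|\nabla K_{s,t}f|)\leq C\,\big(1\wedge(t-s)\big)^{-1/2}
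e^{-\lambda(t-s)}\|f\|_{\LL_1(E)} .
\]
If $t-s\leq1$, then $s\geq1$ and $\rho_s^j\leq C$, so this is
Lemma~\ref{std}(a). Otherwise, write
$K_{s,t}=K_{s,s+1/2}K_{s+1/2,t-1/2}K_{t-1/2,t}$. Use Lemma~\ref{std}(a) for the
outer factors and $(S_\lambda)$ for the middle one.

Integrating in $s$ gives $|\sigma^j_t(f_j)|\leq Cte^{-\lambda t}\kappa_j\gamma_j$.
The proposition follows from (\ref{rep}) and the Cauchy--Schwarz
inequality.\cqfd

\subsection{Proof of Theorem \ref{T3}}\label{pT3}

{\em (i)$\Leftrightarrow$(ii).} The direct implication follows from the Banach
fixed point theorem. Conversely, assume (ii). Let $\lambda>0$ and $T$ be such
that
\begin{equation}\label{loc}
\|D\Phi_T(\pi)\|<e^{-\lambda T}\quad\mbox{and}\quad
\beta(K^\pi_{0,T})<e^{-\lambda T}.
\end{equation}
By Lemma~\ref{std}(b), these inequalities persist on an open total variation
ball $\mathcal B$ around $\pi$, which $\Phi_T$ then maps into itself. For
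integers $l\geq1/T$, the sets $\{\mu:\Phi_{lT}(\mu)\in\mathcal B\}$ are weakly
open and increasing, and they cover the compact space $\Pa(E)$. So one of them is
all of $\Pa(E)$. The chain rule and the submultiplicativity of $\beta$ now give
$(S_\lambda)$.

{\em (i)$\Rightarrow$(iii).} Given $\lambda'<\lambda$, choose $t$, and then
$N_0$, so that the factor in Proposition~\ref{block2} is at most
$e^{-\lambda't}$. Iterate, and use (B1) on the remaining time interval. Each of
the systems with $N<N_0$ is an elliptic diffusion on a compact manifold. For
$t\geq2$ it therefore satisfies
\[
\|\nabla P_tF\|_\infty\leq Ce^{-ct}\big\|F-\textstyle\int F\big\|_{\LL_2(E^N)}
\leq Ce^{-ct}(P_t|\nabla F|^2)^{1/2}.
\]

{\em (iii)$\Leftrightarrow$(iv).} This is (B3).

{\em (iv)$\Rightarrow$(i).} Apply (iv) to $\mu^{\otimes N}$ and
$\eta^{\otimes N}$, pass to the one particle marginals by exchangeability, and
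let $N\to\infty$. By Lemma~\ref{std} we get
$W_2(\Phi_t\mu,\Phi_t\eta)\leq Ce^{-\lambda t}W_2(\mu,\eta)$. The distance in
$\HH$ is dominated both by $W_2$ and by total variation. For densities bounded
below, $W_2$ is dominated by the $\LL_2$ distance, by the Benamou--Brenier
formula along the linear interpolation. Hence, by Lemma~\ref{std},
\[
\|\Phi_{t+2}\mu-\Phi_{t+2}\eta\|\leq CW_2(\Phi_{t+1}\mu,\Phi_{t+1}\eta)
\leq Ce^{-\lambda t}W_2(\Phi_1\mu,\Phi_1\eta)\leq Ce^{-\lambda t}\|\mu-\eta\| .
\]

{\em Proof of (\ref{ent}).} The passage from contraction to functional
inequalities follows ideas of \cite{dgw,fyw2}. Fix $T$ such that $P=P_T$
contracts $W_2$ by a factor $1/2$ for all $N$. For $\mu=f\pi^N$, set
$\mu'=(Pf)\pi^N$ and $\mu_x=fP(x,\cdot)/Pf(x)$. Then $\mu=\int\mu'(dx)\mu_x$, and
\[
H(\mu|\pi^N)=H(\mu'|\pi^N)+\int\mu'(dx)\,H(\mu_x|P(x,\cdot)).
\]
By (B1), (B2) and the convexity of $W_2^2$, we have
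$W_2(\mu,\mu'P)^2\leq CH(\mu|\pi^N)$. Thus
\[
W_2(\mu,\pi^N)\leq\big(CH(\mu|\pi^N)\big)^{1/2}+\tfrac12W_2(\mu',\pi^N),\qquad
H(\mu'|\pi^N)\leq H(\mu|\pi^N).
\]
Since $E^N$ has finite diameter, iteration gives the first inequality in
(\ref{ent}). For $t\geq1$, (B1) and (iv) then give
\[
H(\mu P_t|\pi^N)\leq CW_2(\mu P_{t-1},\pi^N)^2\leq Ce^{-2\lambda t}H(\mu|\pi^N).
\]
For $t\leq1$ we use the fact that relative entropy does not increase.\cqfd

\section{Mean field Gibbs measures}\label{s6}

We now prove Theorem~\ref{T4}. We write $I(f\pi^N)=\pi^N(|\nabla f|^2/f)$.

\subsection{Logarithmic Sobolev inequalities}

{\em (iv)$\Rightarrow$(i).} By (\ref{ent}) there is $T$, independent of $N$, with
$H(\mu P_T|\pi^N)\leq H(\mu|\pi^N)/2$. Reversibility and (B1) give
$I(\mu P_s)\leq e^{Cs}I(\mu)$. Hence
\[
\tfrac12H(\mu|\pi^N)\leq H(\mu|\pi^N)-H(\mu P_T|\pi^N)
=\tfrac12\int_0^TI(\mu P_s)\,ds\leq CI(\mu).
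\]

{\em (i)$\Rightarrow$(ii).} Let $\mu$ be a smooth positive density. Sanov's
theorem and Varadhan's lemma give
$N^{-1}H(\mu^{\otimes N}|\pi^N)\to\Fa(\mu)-\min\Fa$. The law of large numbers
gives $N^{-1}I(\mu^{\otimes N})\to\Ia(\mu)$. This proves the inequality.
Minimizers are critical points, so they are smooth and positive. By (B2), each
minimizer $\pi$ satisfies $W_2(\pi^{\otimes N},\pi^N)=o(\sqrt N)$. Since
$W_2(\pi^{\otimes N},\pi'^{\otimes N})=\sqrt N\,W_2(\pi,\pi')$, there is only one.

{\em (ii)$\Rightarrow$(iii).} A critical point has $\Ia=0$, so it is the
minimizer $\pi$. We now argue as in \cite{ov}. Along the flow
$\frac d{dt}\Fa=-\Ia/2$, so the flow converges to $\pi$, and
$\frac d{dt}(\Fa-\min\Fa)^{1/2}\leq-c\,\Ia^{1/2}$. The speed of the flow for
$W_2$ is at most $\Ia^{1/2}/2$. Integrating in time gives
$W_2(\mu,\pi)^2\leq C(\Fa(\mu)-\Fa(\pi))$. Take $\mu=\pi+s\sigma$ with $\sigma$
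smooth, and let $s\to0$. We obtain $\sigma(f)^2\leq CQ(\sigma)$ for every
$1$-Lipschitz function $f$. This extends to $\sigma\in\LL_2(E)$ by density, so
$\pi$ is nondegenerate.

{\em (iii)$\Rightarrow$(iv).} After time $1$, each orbit is relatively compact
among smooth positive densities. The free energy decreases strictly except at
critical points. By LaSalle's invariance principle, every orbit converges to
$\pi$. The equation linearized at $\pi$ has generator
\[
\La\sigma=\tfrac12\operatorname{div}\big(\pi\nabla(\sigma/\pi+V\sigma)\big).
\]
The form $Q$ is positive definite and is a compact perturbation of a coercive
form. It is therefore equivalent to the squared $\LL_2$ norm on densities of zero
mass. For this scalar product, $\La$ is self-adjoint with compact resolvent, and
\[
Q(\sigma,\La\sigma)=-\tfrac12\,\pi\big(|\nabla(\sigma/\pi+V\sigma)|^2\big).
\]
The right side vanishes only if $\sigma/\pi+V\sigma$ is constant, which forces
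$Q(\sigma)=0$. So the top eigenvalue $-\lambda_1$ of $\La$ is negative. By the
smoothing property in Lemma~\ref{std}(b),
$\|D\Phi_t(\pi)\|\leq Ce^{-\lambda_1t}$ in total variation. Thus condition (ii)
of Theorem~\ref{T3} holds.\cqfd

\subsection{Convergence of the spectral gaps}

Let $\La_N$ be the generator of (\ref{sde}), and let $\lambda^N$ be its spectral
gap.

{\em Lower bound.} By Lemma~\ref{std}(a), we also have
$\beta(K^\pi_{0,t})\leq Ce^{-\lambda_2t}$. Hence (\ref{loc}) holds for every
$\lambda<\min(\lambda_1,\lambda_2)$ if $T$ is large. By Section~\ref{pT3}, so
does $(S_\lambda)$. Applying Theorem~\ref{T3}(iii) to an eigenfunction of $\La_N$
gives $\liminf\lambda^N\geq\min(\lambda_1,\lambda_2)$.

{\em Upper bound.} By stability and Lemma~\ref{std}(b), there is $T$ such that
$\|\Phi_T(\mu)-\pi\|_\HH\leq\frac12\|\mu-\pi\|_\HH$ for all $\mu$. Run the system
in equilibrium over $[0,T]$ and use Lemma~\ref{std}(c). This shows that
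$\|m(x)-\pi\|_\HH$ has norm at most $C/\sqrt N$ in $\LL_4(\pi^N)$. In particular,
the first marginal of $\pi^N$ tends to $\pi$. The test functions $f(x^1)$ in the
Rayleigh quotient then give $\limsup\lambda^N\leq\lambda_2$.

Next, let $\La\sigma=-\lambda_1\sigma$ with $\sigma\neq0$, and put
$f=\sigma/\pi+V\sigma$. This function is smooth and not constant. By
self-adjointness, $(\La\sigma')(f)=-\lambda_1\sigma'(f)$ for every $\sigma'$ of
zero mass. So $F(x)=\sqrt N\,(m(x)-\pi)(f)$ satisfies
\[
\La_NF(x)=-\lambda_1F(x)
+\sqrt N\int b(y,z)\cdot\nabla f(y)\,(m(x)-\pi)^{\otimes2}(dy,dz).
\]
In $\LL_2(\pi^N)$, the function $F$ is bounded and the last term tends to $0$.
The Dirichlet form of $F$ is therefore $\lambda_1\Var_{\pi^N}(F)+o(1)$. It also
converges to $\frac12\pi(|\nabla f|^2)>0$. Hence the Rayleigh quotient of $F$
tends to $\lambda_1$, and $\limsup\lambda^N\leq\lambda_1$.\cqfd

\section{Appendix. Proof of Lemma \ref{std}}

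(a) The spatial derivatives of $b(\cdot,\eta)$ are bounded uniformly in $\eta$.
The claims follow from the classical Gaussian estimates for fundamental
solutions and their derivatives \cite{friedman}. The same theory shows that
$K^\eta_{r,s}$ is bounded on each space $C^l(E)$ over bounded time intervals, and
that it maps $\LL_1(E)$ into $C^l(E)$ when $s-r\geq1/2$.

(b) Let $\varsigma_s=\Phi_s(\mu)-\Phi_s(\eta)$. Duhamel's formula gives
\[
\varsigma_s(f)=(\mu-\eta)K^\eta_{0,s}(f)
+\int_0^s\Phi_r(\mu)\big(b(\cdot,\varsigma_r)\cdot\nabla K^\eta_{r,s}f\big)\,dr .
\]
Taking $f=b(y,\cdot)$ and using Gronwall's lemma, we find
$\|b(\cdot,\varsigma_s)\|_\infty\leq C_s\|\mu-\eta\|_\HH$. By (a), treating
$r\leq1/2$ and $r\geq1/2$ separately,
\[
\Phi_r(\mu)(|\nabla K^\eta_{r,1}f|)\leq C(1-r)^{-1/2}\|f\|_{\LL_1(E)} .
\]
Hence $|\varsigma_1(f)|\leq C\|\mu-\eta\|_\HH\|f\|_{\LL_1(E)}$, which is the
smoothing property. The identity
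\[
K^\mu_{r,s}-K^\eta_{r,s}
=\int_r^sK^\mu_{r,u}\,b(\cdot,\varsigma_u)\cdot\nabla K^\eta_{u,s}\,du
\]
and (a) show that $K^\eta_{r,s}$ and $\nabla K^\eta_{r,s}$ are Lipschitz in
$\eta$ as operators on bounded functions. The linearized equation is thus a
Volterra equation with an integrable kernel that depends continuously on $\eta$.
This gives uniqueness, boundedness and continuity. Subtracting it, with
$\sigma=\mu-\eta$, from Duhamel's formula leaves a source of order
$\|\mu-\eta\|^2$. This proves differentiability.

(c) We use the coupling of \cite{sz}. Let $\bar\xi^i$ solve
$d\bar\xi^i_s=b(\bar\xi^i_s,\eta_s)ds+dB^i_s$ with $\bar\xi^i_0=x^i$. These
processes are independent, with marginals $\rho^i_s$. The map $y\mapsto\delta_y$
is bounded and Lipschitz from $E$ into the Hilbert space $\HH$. The moment
inequality for sums of independent Hilbert space valued variables gives
$\|\sum_iu_i(\delta_{\bar\xi^i_s}-\rho^i_s)\|_\HH=O(|u|)$. Apply this with
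$u_i=1/N$. Gronwall's lemma then gives
$\operatorname{dist}(\xi^i_s,\bar\xi^i_s)=O(N^{-1/2})$ for each $i$. The claim
follows because $\sum_i|u_i|\leq\sqrt N|u|$.\cqfd

\end{document}
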